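# Knapp examples determine $L^2$ Fourier restriction in dimensions up to five

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the critical $L^2$ restriction exponent of every compact smooth submanifold of $\mathbb R^N$ with $N\le5$, and of every compact smooth two-dimensional surface in any codimension. It is the exponent given by Knapp examples, and no curvature or convexity assumption is needed. We also prove the Stein–Tomas inequality for every smooth hypersurface in $\mathbb R^4$ and $\mathbb R^5$, with any power of the curvature above the affine one as damping factor.

## 1. Introduction

For a finite measure $\mu$ on $\mathbb R^N$ and $2\le p<\infty$, put $E_\mu f(x)=\int e^{ix\cdot\xi}f(\xi)\,d\mu(\xi)$. The $L^2$ restriction problem asks when $E_\mu:L^2(\mu)\to L^p(\mathbb R^N)$ is bounded. For a graph, this is a Strichartz estimate. Define
$$\mathcal E_p(\mu,R)=\|E_\mu\|_{L^2(\mu)\to L^p(B_R)},\qquad \kappa_p(\mu,R)=\sup_L\frac{\mu(L)^{1/2}}{|L|^{1/p}},$$
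where $L$ ranges over ellipsoids with all semi-axes at least $1/R$, and $1\le R\le\infty$. Knapp's example $f=1_L$ has $|E_\mu f|\ge\mu(L)/2$ on the dual ellipsoid. Hence
$$\mathcal E_p(\mu,R)\gtrsim\kappa_p(\mu,R).$$
Finiteness of $\kappa_p(\mu,\infty)$ is Oberlin's condition [Ob1, Gr]. The question is whether Knapp examples are the only obstruction.

### Previous results

Tomas and Stein [To, St] treated hypersurfaces of nonvanishing curvature. Curves are well understood [Dr, Sv]. Ikromov and Müller [IM] found the sharp range, endpoint included, for a class of surfaces in $\mathbb R^3$ containing all analytic surfaces of finite type.

Apart from curves, sharp results for $N\ge4$ have, to my knowledge, been confined to special classes. Examples are convex hypersurfaces of finite line type [Io] and certain quadratic or homogeneous manifolds [Ch, DI, CMP]. Sharp Fourier decay was recently found for polynomial graphs in $\mathbb R^4$ with identically zero curvature [IT].

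For the damping factor $|\det D^2\phi|^{1/(N+1)}$, Sjölin [Sj] settled the planar case. In $\mathbb R^3$, the Stein–Tomas inequality was proved for homogeneous polynomials by Carbery, Kenig and Ziesler [CKZ], and for mixed homogeneous surfaces by Palle [Pa]. Li [Li] proved it for all smooth surfaces in $\mathbb R^3$ with the power $\frac14+\varepsilon$. In higher dimensions, Oberlin [Ob2] has uniform estimates short of the Stein–Tomas exponent, and Lee and Oh [LO] reach that exponent for convex analytic hypersurfaces of finite type in $\mathbb R^4$.

### New results

Throughout, we assume
$$N\le5\quad\text{or}\quad k\le2.$$
Let $\mathcal M_d$ be the class of measures $\Phi_*(dy|_\Omega)$, where $\Omega\subset\mathbb R^k$ is bounded and the graph of $\Phi:\Omega\to\mathbb R^N$ is semialgebraic of complexity at most $d$. This means that the graph is a Boolean combination of at most $d$ polynomial inequalities of degree at most $d$. The class is invariant under invertible affine maps of $\mathbb R^N$.

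**Theorem A.** If $\mu\in\mathcal M_d$ is supported in the unit ball, then for $1\le R<\infty$ and $\varepsilon>0$,
$$\mathcal E_p(\mu,R)\le C(N,k,d,p,\varepsilon)\,R^\varepsilon\,\kappa_p(\mu,R).$$

**Theorem B.** Let $\sigma$ be surface measure on a compact $C^\infty$ submanifold of $\mathbb R^N$ of dimension $k$, possibly with boundary. Then $\mathcal E_p(\sigma,R)\lesssim_\varepsilon R^\varepsilon\kappa_p(\sigma,R)$. Moreover, put
$$p_*=\inf\{p\ge2:\ \sigma(L)\lesssim|L|^{2/p}\text{ for all ellipsoids }L\}.$$
Then $E_\sigma:L^2(\sigma)\to L^p(\mathbb R^N)$ is bounded for $p>p_*$ and unbounded for $2\le p<p_*$.

**Theorem C.** Let $2\le N\le5$, and let $\phi$ be smooth near $[0,1]^{N-1}$. For every $\varepsilon>0$,
$$\Big(\int_{[0,1]^{N-1}}|\hat g(y,\phi(y))|^2\,|\det D^2\phi(y)|^{\frac1{N+1}+\varepsilon}dy\Big)^{1/2}\le C_{\phi,\varepsilon}\|g\|_{L^{\frac{2(N+1)}{N+3}}(\mathbb R^N)}.$$

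The power $\frac1{N+1}$ cannot be lowered, as Knapp's example for $\phi=|y|^4$ shows. For general smooth $\phi$, one cannot take $\varepsilon=0$ [Sj, CZ, Li].

We do not settle the endpoint $p=p_*$, the mixed norms considered in [Pa], or the case where $N\ge6$ and $k\ge3$. The dimensional hypothesis is used only in Proposition 3.1.

### Method

We induct on the ratio between the size of the frequency support and the frequency resolution. The inductive step is proved by compactness. A sequence of counterexamples yields a probability measure on phase space. We group a positive part of this measure into affine subspaces, each determined by two of its points.

The grouping is a form of the bush and two-ends arguments of Bourgain and Wolff [Bo, Wo]. Its gain exactly cancels the loss in the elementary orthogonality inequality for disjoint boxes (compare [TVV]).

We use standard semialgebraic geometry [BCR]: quantifier elimination, semialgebraic choice and cell decomposition, all with bounds on complexity. *Nash* means analytic and semialgebraic. We write $Q=[0,1]^m$, and $B$ for a closed unit ball.

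## 2. Semialgebraic measures are stable in tangential directions

A semialgebraic subset of $Q$ of bounded complexity and measure $\alpha$ contains a ball of radius $\gtrsim\alpha$. This is because the $r$-neighbourhood of its boundary has measure $O(r)$ [Wk].

**Lemma 2.1.** Let $g$ be a semialgebraic function of bounded complexity on $S\subset Q$. Outside a subset of $S$ of measure $O(1/M)$, the function $g$ is locally $C^1$ and $|\nabla g|\le M|g|$.

*Proof.* By cell decomposition and Fubini we may take $m=1$. Up to finitely many points, the exceptional set consists of $O(1)$ intervals $I$ on which $|g'|>M|g|>0$.

There is a nontrivial polynomial relation $\sum_l a_l(t)g(t)^l=0$ of bounded degree. Choose an interval $I'\subset I$ with $|I'|\gtrsim|I|$, at distance at least $|I'|$ from all complex roots of the nonzero $a_l$. On $I'$, each $|a_l|$ is constant up to a bounded factor.

The two largest terms in the relation are comparable. So on $I'$ the values of $\log|g|$ lie in $O(1)$ intervals of length $O(1)$. Therefore $M|I'|\lesssim1$. ∎

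**Lemma 2.2.** Let $\gamma$ be a Nash map from a neighbourhood of $Q$ to $\mathbb R^N$. Let $\mu_j\in\mathcal M_d$, let $h_j,\eta_j\to0^+$, and fix $\Lambda>0$. After passing to a subsequence, there is a nonzero polynomial $q$ on $\mathbb R^m$ with the following property. For every compact $Q_0\subset Q\setminus\{q=0\}$ and all large $j$,
$$\mu_j\big(B(\zeta+h_jD\gamma(s)a,\,2h_j)\big)\ge2^{-k}\mu_j\big(B(\zeta,h_j)\big)\tag{1}$$
whenever $s\in Q_0$, $|\zeta-\gamma(s)|\le\eta_j$ and $|a|\le\Lambda$.

*Proof.* Volume does not depend semialgebraically on parameters, so we use a rearrangement. For a bounded semialgebraic $S\subset\mathbb R^k$, define $S^\sharp\subset(0,\infty)^k$ recursively. If $k=1$, put $S^\sharp=(0,|S|)$. In general, put
$$(\lambda',\lambda_k)\in S^\sharp\iff\lambda'\in\{y':|S_{y'}|>\lambda_k\}^\sharp,$$
where $S_{y'}\subset\mathbb R$ is the fibre over $y'$.

By induction, this operation preserves volume and inclusion, and $S^\sharp$ is closed under decreasing coordinates within $(0,\infty)^k$. It takes semialgebraic families to semialgebraic families, because the length of a union of boundedly many intervals is a semialgebraic function of the endpoints.

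Let $\Phi_j$ define $\mu_j$, drop the index on $h_j$, and put $F(\zeta,r)=(\Phi_j^{-1}B(\zeta,r))^\sharp$. Let $S_j$ be the set of $s\in Q$ for which there are $\zeta,a$ as in the statement and $\lambda$ with
$$\lambda\in F(\zeta,h),\qquad \lambda/2\notin F(\zeta+hD\gamma(s)a,2h).\tag{2}$$
These sets have bounded complexity, and (1) holds for $s\notin S_j$.

We claim that $|S_j|\to0$. Suppose instead that $|S_j|\ge\alpha>0$ along a subsequence. Choose witnesses $\zeta(s)=\gamma(s)+e(s)$, $a(s)$ and $\lambda(s)$ semialgebraically. By Lemma 2.1, $S_j$ contains a ball of radius independent of $j$ on which
$$|De|\le C\eta_j,\qquad|\nabla\log\lambda_l|\le C\quad(1\le l\le k).$$
Let $s$ be its centre and $s'=s+ha(s)$. For large $j$ we have $\lambda(s')\ge\lambda(s)/2$ coordinatewise, and
$$|\zeta(s')-\zeta(s)-hD\gamma(s)a(s)|=O(h^2+h\eta_j)\le h.$$
Hence $\lambda(s)/2\in F(\zeta(s'),h)\subset F(\zeta(s)+hD\gamma(s)a(s),2h)$. This contradicts (2) and proves the claim.

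Every point of $S_j$ therefore lies within $o(1)$ of $\partial S_j$. This boundary lies in the zero set of a polynomial $q_j$ of bounded degree and unit norm. Take for $q$ a subsequential limit of the $q_j$. ∎

## 3. Affine subspaces determined by two points

Let $m\ge1$, let $O\supset Q$ be an open cube, and let $\gamma:O\to\mathbb R^n$ be a Nash embedding. Assume that $m\le2$ or $n\le5$. Write $\mathcal N_s=\ker D\gamma(s)^T$ for the normal space.

Fix a countable real closed field $\mathbb F\subset\mathbb R$ over which $\gamma$ is defined. There are only countably many $\mathbb F$-semialgebraic sets. For a point $a$ of a Euclidean space, let $X(a)$ be one of least dimension containing $a$. Then:

- $X(a)$ is a smooth manifold near $a$.
- Every $\mathbb F$-semialgebraic property of $a$ holds near $a$ in $X(a)$.
- Every $\mathbb F$-semialgebraic map $F$ defined at $a$ is, near $a$, a smooth submersion $X(a)\to X(F(a))$.

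In each case the exceptional points, or the critical values, form an $\mathbb F$-semialgebraic set of smaller dimension. We call $s\in Q$ *generic* if $\dim X(s)=m$.

Identify a linear subspace $W\subset\mathbb R^n$ with its orthogonal projection $P$. A *variation* of $W$ is a smooth curve $P_t$ in $X(P)$ with $P_0=P$. Dots denote derivatives at $t=0$.

**Definition.** A vector $v\in W$ is *rigid in $W$* if every variation with $\dot Pv=0$ has $\dot P=0$.

For $w\in W$, put $w_t=P_tw$, so that $\dot w=\dot Pw\perp W$. Since $\dot P=\dot PP+P\dot P$ is symmetric, $\dot P$ vanishes as soon as $\dot w\in W$ for all $w\in W$. If $W$ is an $\mathbb F$-semialgebraic function of some parameters, then every variation of $W$ is induced, to first order, by varying those parameters.

**Proposition 3.1.** Let $s$ be generic, and let $\nu$ be a probability measure on a translate of $\mathcal N_s$. There are a proper affine subspace $V\subset\mathbb R^n$, with direction $W$, and points $z,z'\in\operatorname{supp}(\nu|_V)$ such that $z-z'$ is rigid in $W$.

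*Proof.* If $\nu$ has an atom, let $V$ be that point. If $\nu$ has no atom but gives positive mass to a line, let $V$ be that line and take $z\ne z'$.

Otherwise put $Y=\operatorname{supp}\nu$. Then $Y-Y$ contains infinitely many directions, so $\dim\mathcal N_s\ge2$. Thus $m\le2$ or $(m,n)=(3,5)$. We shall find a proper subspace $W\supset Y-Y$ in which some $v\in Y-Y$ is rigid.

We use the following observation, valid for any set $Y$.

$(*)$ *Let $\mathcal C$ be a union of lines through the origin, no three of them coplanar. If a linear map $F$ sends $Y-Y$ into $\mathcal C$, then it sends $Y-Y$ into one line.*

Indeed, fix $z_0\in Y$. The vectors $F(z-z_0)$, $F(z'-z_0)$ and their difference all lie in $\mathcal C$, so the first two are proportional. For $r\ge2$, the observation applies to multiples of $r$-th powers of linear forms.

**Case 1: $m\le2$.** For $w\in\mathbb R^n$, consider the germ $f_w=w\cdot(\gamma(s+\cdot)-\gamma(s))$.

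If $f_v\equiv0$ for all $v\in Y-Y$, take $W=\{w:w\cdot\gamma\text{ is constant}\}$. This space is defined over $\mathbb F$, so all its variations are trivial. Otherwise, let $r\ge2$ be the least order of vanishing of the $f_v$ with $v\in Y-Y$.

Suppose that for some such $v$, no nonzero constant vector field annihilates the degree $r$ part of $f_v$. This always holds if $m=1$. Take $W=\{w:\operatorname{ord}f_w\ge r\}$, which is a function of $s$. If $\dot v=0$, differentiating the defining condition shows that $\dot s\cdot\nabla f_v$ has order at least $r$. Hence $\dot s=0$, and $v$ is rigid.

In the remaining case $m=2$. By $(*)$, all the degree $r$ parts are multiples of a single $r$-th power of a linear form. We now run Varchenko's algorithm [Va] on all the $f_v$ at once.

At stage $j\ge1$ we have a polynomial $\psi(x)=c_1x+\dots+c_jx^j$, and we write
$$f_w(x,y)=w\cdot\big(\gamma(s_1+x,\ s_2+y+\psi(x))-\gamma(s)\big).$$
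The following property is maintained:

$(\mathrm I_j)$ For $v\in Y-Y$, every monomial $x^\alpha y^\beta\ne y^r$ of $f_v$ satisfies $\alpha+j\beta>jr$. The monomial $y^r$ occurs in $f_{v_0}$ for some $v_0\in Y-Y$.

After possibly interchanging the coordinates, we can arrange $(\mathrm I_1)$.

If $w,s,c_1,\dots,c_j$ vary, with $w\in\mathcal N_s$ at $t=0$, then the derivative of $f_w$ is
$$f_{\dot w}+Zf_w,\qquad Z=\dot s_1\partial_x+b(x)\partial_y,\qquad b=\dot s_2+\dot\psi-\dot s_1\psi'.\tag{3}$$
Here $\deg b\le j$. Moreover, $Z=0$ forces $\dot s=0$ and $\dot c_1=\dots=\dot c_j=0$.

Give $x$ and $y$ the weights $1$ and $a$. Choose the largest $a\in(j,j+1]$ for which all monomials of all $f_v$, $v\in Y-Y$, have weight at least $ar$. Let $F_v$ be the part of $f_v$ of weight exactly $ar$. Call $F_v$ *degenerate* if it is a multiple of $x^{ar}$ or of $(y-cx^a)^r$, where $c=0$ unless $a$ is an integer.

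*Suppose some $F_v$ is not degenerate.* Let $W$ consist of those $w$ for which all monomials of $f_w$ have weight at least $ar$. Then $Y-Y\subset W\subset\mathcal N_s$, and $W$ is a function of $(s,c_1,\dots,c_j)$.

If $\dot v=0$, then $Zf_v$ has weight at least $ar$ by (3). All terms of $Z$ have negative weight. So if $Z\ne0$, its part of lowest weight annihilates $F_v$. That part is a multiple of $x^i\partial_y$ or of $\partial_x+cx^{a-1}\partial_y$, and either alternative makes $F_v$ degenerate. Thus $Z=0$, and $v$ is rigid.

*Suppose all $F_v$ are degenerate.* By $(*)$ they are multiples of one form $(y-cx^a)^r$. If $a<j+1$, this form is $y^r$, contradicting the maximality of $a$. So $a=j+1$, and adding $cx^{j+1}$ to $\psi$ gives $(\mathrm I_{j+1})$.

*Suppose the algorithm never stops.* In the coordinates of stage $j$, put $W_j=\{w:f_w\in(x^j,y)^r\}$, where $(x^j,y)$ denotes the ideal. These subspaces of $\mathcal N_s$ decrease and contain $Y-Y$. Choose $j$ with $W_j=W_{j+1}$, and let $W=W_j$, regarded as a function of $(s,c_1,\dots,c_j)$.

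If $\dot v_0=0$, then $Zf_{v_0}\in(x^j,y)^r$. By $(\mathrm I_j)$, also $\partial_xf_{v_0}\in(x^j,y)^r$. Since the lowest-weight part of $f_{v_0}$ is a nonzero multiple of $y^r$, it follows that $x^j$ divides $b$.

Every $w\in W=W_{j+1}$ has $f_w\in(x^{j+1},y)^r$, and hence $Zf_w\in(x^j,y)^r$. By (3), $\dot w\in W$. Thus $\dot P=0$, and $v_0$ is rigid.

**Case 2: $(m,n)=(3,5)$.** Consider the pencil of quadratic forms $q_v=v\cdot D^2\gamma(s)$, $v\in\mathcal N_s$. Let $S_0\subset\mathbb R^3$ be their common kernel.

First try $W=\mathcal N_s$. Differentiating $w_t\cdot D\gamma(s_t)=0$ shows that $\dot w=0$ if and only if $\dot s\in\ker q_w$. If some $q_v$ is nondegenerate on $\mathbb R^3/S_0$, then this holds for all but finitely many directions $v$. In that case some $v\in Y-Y$ is rigid.

Otherwise, $(*)$ shows that the forms cannot all have rank at most one. So some form $q_0$ has rank two, $S_0=0$, and all the forms are singular.

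Let $e_3$ span $\ker q_0$, and let $q_0,q_1$ span the pencil. The linear term of $\det(q_0+tq_1)\equiv0$ gives $q_1(e_3,e_3)=0$. The functional $\ell=q_1(e_3,\cdot)$ is nonzero. Complete $e_3$ to a basis with $\ell(e_1)=0$ and $\ell(e_2)=1$. Then
$$0=\det(q_0+tq_1)=-t^2(q_0+tq_1)(e_1,e_1).$$
Hence all the forms vanish on the plane $S=\ker\ell$, and $q_v=\ell\,\ell_v$ for linear forms $\ell_v$.

Since $S_0=0$, the map $v\mapsto\ell_v|_S$ is an isomorphism $\mathcal N_s\to S^*$. It follows that:

- each $q_v$ with $v\ne0$ has rank two;
- the kernels of these forms fill $S$;
- $S$ is the only plane on which all the forms vanish.

As $s$ is generic, the same holds at all nearby $s'$, with a smoothly varying plane $S(s')$.

We next use the classical linearity of contact loci, whose proof we recall. On $\{(s',v):0\ne v\in\mathcal N_{s'}\}$, the differential of $(s',v)\mapsto v$ has kernel $\ker q_v\times\{0\}$. So this map has constant rank four, and locally it maps onto a hypersurface $\Sigma$ with curves as fibres. The function $v\cdot\gamma(s')$ has differential $\gamma(s')\cdot dv$, so it descends to $\Sigma$. Consequently, along a fibre, the restriction of the functional $\gamma(s')$ to $T_v\Sigma$ is constant. Thus $\gamma$ maps each fibre to a line segment.

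The analytic manifold $\gamma(O)$ therefore contains a segment through $\gamma(s)$ in every direction of the plane $\Pi=\gamma(s)+D\gamma(s)S$. So it contains a neighbourhood of $\gamma(s)$ in $\Pi$. At points $\gamma(s')$ of this neighbourhood, all second fundamental forms vanish along $\Pi$. By uniqueness, $D\gamma(s')S(s')=D\gamma(s)S$.

Now take $W=(D\gamma(s)S(s))^\perp\supset\mathcal N_s$, as a function of $s$. We have just shown that $\dot s\in S$ implies $\dot P=0$. Let $0\ne v\in Y-Y$ and suppose $\dot v=0$. Differentiating $v_t\perp D\gamma(s_t)S(s_t)$ gives $q_v(\dot s,e)=0$ for all $e\in S$. This says that $\ell(\dot s)\ell_v|_S=0$. Hence $\dot s\in S$, and $v$ is rigid. ∎

Put $T(z,s)=(s,D\gamma(s)^Tz)$. This map labels the translates of the normal spaces.

**Proposition 3.2.** Let $\mathbb P$ be a nonzero finite measure on $B\times Q\subset\mathbb R^n\times\mathbb R^m$ under which $s$ is almost surely generic. There are open balls $D,D'\subset\mathbb R^n$ and constants $c_0,C_0>0$ with the following property.

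For every $0<\delta<1$ there are finitely many open $\delta$-neighbourhoods $X_b$ of proper affine subspaces, and disjoint compact sets $\mathcal T_b\subset Q\times\mathbb R^m$, such that:

(i) no point lies in more than $C_0$ of the sets $(X_b\cap D)\times(X_b\cap D')$;

(ii) $\displaystyle\sum_b\ \min_{U\in\{D,D'\}}\mathbb P\{T\in\mathcal T_b,\ z\in X_b\cap U\}\ge c_0$.

*Proof.* A *chart* consists of an $\mathbb F$-semialgebraic set $\mathcal W$ of proper subspaces, rational balls $D,D'$, and an integer $C$ such that
$$\|P-P'\|\le C|(P-P')(z-z')|\qquad(P,P'\in\mathcal W,\ z\in D,\ z'\in D').\tag{4}$$
There are countably many charts. Rigidity of $v$ says that $P\mapsto Pv$ is an immersion on $X(W)$ at $W$. This map is then locally bi-Lipschitz, and it remains so when $v$ is slightly perturbed. So every triple $(W,z,z')$ from Proposition 3.1 belongs to a chart.

Let $\nu_T$ be the conditional law of $z$ given $T$. It is carried by a translate of $\mathcal N_s$. By Proposition 3.1 and countability, there are a chart, a number $\alpha>0$, and a set of labels $T$ of outer measure $w>0$ with the following property. For each of these labels, some affine subspace $V$ with direction in $\mathcal W$ satisfies $\nu_T(V\cap D)>\alpha$ and $\nu_T(V\cap D')>\alpha$.

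Write $V=a+W$ with $a\perp W$ and $|a|\le1$. Then $\operatorname{dist}(z,V)=|z-Pz-a|$. Among all such pairs $(P,a)$ with $P\in\mathcal W$, choose a maximal $\delta/2$-separated family for the metric $\|P-P'\|+|a-a'|$. Let $X_b$ be the $\delta$-neighbourhoods of the corresponding subspaces.

If $(z,z')$ lies in two of the products in (i), then (4) gives $\|P-P'\|\le4C\delta$. It follows that $|a-a'|=O(\delta)$. This proves (i).

Each $V\cap B$ lies in some $X_b$. So the Borel sets
$$\{T:\nu_T(X_b\cap D)>\alpha,\ \nu_T(X_b\cap D')>\alpha\}$$
have a union of measure at least $w$. Choose disjoint compact subsets $\mathcal T_b$ of them with total measure at least $w/2$. Then (ii) holds with $c_0=\alpha w/2$. ∎

## 4. Proof of Theorem A

### 4.1 The inductive quantity

The letters $\omega,\theta$ denote ellipsoids centred at $0$, and $\omega^*$ is the polar of $\omega$. For a finite family $u=(u_i)$ of functions, put
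$$\rho_\omega(\xi)=\frac{\mu(\xi+\omega)}{|\omega|},\qquad[u]_\omega^2=\sum_i\int\frac{|\hat u_i|^2}{\rho_\omega},\qquad|u|=\Big(\sum_i|u_i|^{p'}\Big)^{1/p'},$$
with the convention $0/0=0$.

Fix $K\ge2$ and $\omega\subset\theta$. Call $u$ *$\theta$-admissible* if $\operatorname{supp}\hat u_i\subset\xi_i+\theta$, where these translates are disjoint and $\xi_i-\xi_{i'}\in K\theta$ for all $i,i'$. Let $A(\omega,\theta)$ be the best constant in
$$\big\||u|\big\|_{L^p(\omega^*)}\le A(\omega,\theta)\,[u]_\omega$$
for such families. The same inequality holds on every translate of $\omega^*$. An affine change of frequency variables multiplies all the constants $A$ by a common factor.

An admissible family has $O(K^N)$ members. By Cauchy–Schwarz,
$$A(\omega,\theta)\lesssim K^N|\omega|^{-1/p}\sup_\xi\mu(\xi+2\theta)^{1/2}.\tag{5}$$
We use families so that this loss in $K$ is paid only once, at the end of the induction.

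**Lemma 4.1.** Let $\omega\subset\omega'\subset\theta'\subset\theta$. Suppose that $\operatorname{supp}\hat u_i\subset\xi_i+2\theta$, that the sets $\xi_i+\theta$ are disjoint, and that all the supports lie in one translate of $3K\theta'$. Then for every $x_0$,
$$\big\||u|\big\|_{L^p(x_0+2\omega'^*)}\le C_NA(\omega',\theta')\,[u]_{2\omega}.$$

*Proof.* We may assume $\omega'=B$ and $x_0=0$. Fix a Schwartz function $\Psi$ with $\operatorname{supp}\hat\Psi\subset B$ and $|\Psi|\ge1$ on $2B$. Put $g_i=\Psi u_i$. We have
$$|\hat\Psi*\hat u_i|^2\le\big(|\hat\Psi|*\rho_{2\omega}\big)\Big(|\hat\Psi|*\frac{|\hat u_i|^2}{\rho_{2\omega}}\Big),\qquad|\hat\Psi|*\rho_{2\omega}\lesssim\rho_{3\omega'}.$$
Hence $[g]_{3\omega'}\lesssim[u]_{2\omega}$.

Cover $3\omega'$ by $O(1)$ translates $e_l+\omega'$. Partition $\mathbb R^N$ into sets $E_l$ on which $\rho_{3\omega'}(\xi)\lesssim\rho_{\omega'}(\xi+e_l)$. Also tile $\mathbb R^N$ by translates $\tau$ of a parallelepiped contained in $\theta'$ and comparable to it. Define $\hat g_{i\tau l}=1_{\tau\cap E_l}\,\hat g_i$.

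Choose modulations $\varphi_\tau$ of one function $\varphi$, with $\|\varphi\|_1\lesssim1$, so that $\hat\varphi_\tau=1$ on $\tau+\omega'$ and the supports of the $\hat\varphi_\tau$ have bounded overlap. Consider the operator
$$(F_{i\tau})_{i,\tau}\longmapsto\Big(\sum_\tau\varphi_\tau*F_{i\tau}\Big)_i.$$
It is bounded on $L^2(\ell^2)$ by Plancherel, and on $L^\infty(\ell^1)$ because $|\varphi_\tau|=|\varphi|$. By interpolation it is bounded on $L^p(\ell^{p'})$. Applying it to $\Psi g_{i\tau l}$ gives
$$\big\||u|\big\|_{L^p(2B)}\le\big\|\Psi|g|\big\|_p\lesssim\sum_l\Big\|\Psi\Big(\sum_{i,\tau}|g_{i\tau l}|^{p'}\Big)^{1/p'}\Big\|_p.$$

Each $\tau$ meets $O(1)$ of the supports of the $\hat g_i$. So for each $l$, the nonzero functions $e^{ie_l\cdot x}g_{i\tau l}$ split into $O(1)$ $\theta'$-admissible families. Each family has $[\,\cdot\,]_{\omega'}\lesssim[g]_{3\omega'}$. Apply the definition of $A(\omega',\theta')$ on unit balls, and sum using the decay of $\Psi$. ∎

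### 4.2 The inductive step

**Proposition 4.2.** Given $\varepsilon>0$, there is $K=K(N,k,d,p,\varepsilon)$ with the following property. If $\mu\in\mathcal M_d$, $\omega\subset\theta$ and $\theta\not\subset K^2\omega$, then there are $\omega\subset\omega'\subset\theta'\subset\theta$ and $0<\delta\le\frac12$ with
$$\frac{|\theta'|}{|\omega'|}=\delta\,\frac{|\theta|}{|\omega|},\qquad A(\omega,\theta)\le\delta^{-\varepsilon}A(\omega',\theta').$$

*Proof.* Suppose that there is a counterexample $(\mu,\omega,\theta)$ for every integer $K$. We pass to subsequences freely and usually suppress the index $K$.

**Step 1: a limit measure.** Normalize so that $\omega=B$ and $\theta$ has semi-axes $r_1\ge\dots\ge r_N\ge1$ along the coordinate axes. Then $r_1>K^2$. We may assume that the number $n$ of semi-axes of length at least $K$ does not depend on $K$. Identify $\mathbb R^n$ with $\mathbb R^n\times\{0\}$, and let $z$ denote the projection of $x$ to $\mathbb R^n$.

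Write $A=A(\omega,\theta)>0$. Choose an admissible family of nonzero functions with
$$\int_B|u|^p=1,\qquad[u]_\omega\le2/A.$$
After a translation in frequency, $\xi_i\in K\theta$ for all $i$. Put $h=1/(Kr_1)$ and $\zeta_i=h\xi_i\in B$, and let $\tilde\mu$ be the image of $\mu$ under $\xi\mapsto h\xi$. Then $h(\xi_i+\theta)\subset B(\zeta_i,1/K)$. Also, $\zeta_i$ lies within $2/K$ of both $\mathbb R^n$ and $\operatorname{supp}\tilde\mu$.

Define a probability measure on pairs $(x,i)$ with $x\in B$ by
$$d\mathbb P_K=|u_i(x)|^{p'}\,|u|(x)^{p-p'}dx.$$
For a set $G$ of such pairs, let $|u|_G(x)$ be the $\ell^{p'}$ norm of the $u_i(x)$ with $(x,i)\in G$. For Borel $X\subset\mathbb R^n$, Hölder's inequality gives
$$\mathbb P_K(G\cap\{z\in X\})\le\big\||u|_G\big\|_p^{p'}\ \mathbb P_K\{z\in X\}^{2-p'}.\tag{6}$$

Let $\mathbb P$ be a weak limit of the laws of $(x,\zeta_i)$. By convergence in the Prokhorov metric, there are $\eta_K\to0$, with $\eta_K\ge1/K$, such that for every Borel set $F$,
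$$\mathbb P_K\{\operatorname{dist}((x,\zeta_i),F)\le\eta_K\}\ge\mathbb P(F)-\eta_K.\tag{7}$$

Under $\mathbb P$, the variable $\zeta$ lies in $\mathbb R^n$. It also lies in an algebraic set of dimension at most $k$. Indeed, any $k+1$ coordinates satisfy on $\operatorname{supp}\tilde\mu$ a polynomial relation of bounded degree and unit norm, and these relations pass to the limit.

Let $m$ be the least dimension of a semialgebraic set that contains $\zeta$ with positive probability. Thus $m\le k$.

**Step 2: the case $m=0$.** Here $\mathbb P\{\zeta=\zeta^0\}=c>0$ for some $\zeta^0$. Fix $\delta$, and keep only the indices with $|\zeta_i-\zeta^0|<\delta$. By (6) and (7), for large $K$ this subfamily has $L^p(B)$ norm at least $(c/2)^{1/p'}$.

Let $\theta'$ be $\theta$ with $r_1$ replaced by $\delta r_1$. For large $K$, the Fourier supports of the subfamily lie in a translate of $3K\theta'$. Lemma 4.1 gives $A\le CA(\omega,\theta')$, with $C$ independent of $\delta$ and $K$. Choosing $\delta\le\frac12$ with $\delta^{-\varepsilon}\ge C$ gives a contradiction.

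**Step 3: grouping when $m\ge1$.** By cell decomposition, there is a Nash embedding $\gamma:O\to\mathbb R^n$ with $\mathbb P\{\zeta\in\gamma(Q)\}>0$. On this event write $\zeta=\gamma(s)$. By minimality of $m$, every semialgebraic subset of $Q$ of lower dimension is null. In particular, $s$ is almost surely generic.

Since $m\le k$ and $n\le N$, Proposition 3.2 applies to the law of $(z,s)$ on this event. It provides $D,D',c_0,C_0$. Fix $\delta$, to be chosen in terms of $c_0,C_0,N,k,p,\varepsilon$ only, and take the corresponding sets $X_b$ and $\mathcal T_b$.

Choose $\beta>0$ so that the $2\beta$-neighbourhoods $\mathcal T_b^+$ of the $\mathcal T_b$ are disjoint. Choose $\Lambda$ and a Schwartz probability density $\varphi$ on $\mathbb R^m$ such that
$$\int_{|y|<\beta}\varphi\ge\tfrac12,\qquad\operatorname{supp}\hat\varphi\subset[-\Lambda,\Lambda]^m.$$
Apply Lemma 2.2 to the measures $\tilde\mu$, with parameters $h$, $2\eta_K$ and $2m\Lambda$. The resulting set $\{q=0\}$ is null. We may therefore shrink the $\mathcal T_b$ so that their projections lie in a compact set $Q_0\subset Q\setminus\{q=0\}$, while (ii) still holds with $c_0/2$.

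Let $G_b$ be the set of pairs $(x,i)$ such that $z\in X_b$ and $(x,\zeta_i)$ lies within $\eta_K$ of
$$\{(x',\gamma(s)):x'\in B,\ T(z',s)\in\mathcal T_b\}.$$
The sets $X_b\cap D$ and $X_b\cap D'$ are open. Approximating them by compact subsets and using (7), we get for large $K$
$$\sum_b\ \min_{U\in\{D,D'\}}\mathbb P_K(G_b\cap\{z\in U\})\ge c_0/4.$$
Put $a_b=\min_U\mathbb P_K\{z\in X_b\cap U\}$. Integrating (i) against the product of two copies of the law of $z$ gives $\sum_ba_b^2\le C_0$. By (6) and Hölder's inequality,
$$\frac{c_0}4\le\sum_b\big\||u|_{G_b}\big\|_p^{p'}a_b^{2-p'}\le C_0^{1-p'/2}\Big(\sum_b\big\||u|_{G_b}\big\|_p^2\Big)^{p'/2}.\tag{8}$$

**Step 4: orthogonality of the groups.** Discard the indices that occur in no $G_b$. For each remaining $i$, choose $s_i\in Q_0$ with $|\zeta_i-\gamma(s_i)|\le\eta_K$. Put
$$\chi_{ib}=\varphi*1_{\{y:\,(s_i,y)\in\mathcal T_b^+\}},\qquad u^b_i(x)=\chi_{ib}\big(D\gamma(s_i)^Tz\big)\,u_i(x).$$
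Then $\chi_{ib}\ge0$ and $\sum_b\chi_{ib}\le1$.

Since $\gamma$ is an embedding, for large $K$ the condition $(x,i)\in G_b$ puts $T(z,s_i)$ within $\beta$ of $\mathcal T_b$. The cutoff is at least $\frac12$ there. Hence $|u|_{G_b}\le2|u^b|$. Also $\operatorname{supp}\hat u_i^b\subset\xi_i+2\theta$ for large $K$, because $D\gamma(s_i)$ takes values in $\mathbb R^n$.

We claim that
$$\sum_b[u^b]_{2\omega}^2\le C_{N,k}\,[u]_\omega^2.\tag{9}$$
Every $\xi\in\operatorname{supp}\hat u_i$ satisfies $|h\xi-\gamma(s_i)|\le2\eta_K$. So (1) gives
$$\rho_{2\omega}(\xi+D\gamma(s_i)a)\ge2^{-k-N}\rho_\omega(\xi)\qquad(|a|\le2m\Lambda).\tag{10}$$
Work on one affine plane parallel to $D\gamma(s_i)\mathbb R^m$, with coordinate $a$. On this plane, $\hat u_i^b$ is the convolution of $\hat u_i$ with $(2\pi)^{-m}\hat\chi_{ib}$. Split $\hat u_i$ into pieces $g_J$ supported on cubes $J$ of side $\Lambda$. The convolutions of $g_J$ are supported in $3J$. By Plancherel, the squares of their $L^2$ norms sum over $b$ to at most $\|g_J\|_2^2$.

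By (10), every value of $1/\rho_{2\omega}$ on $3J$ is at most $2^{k+N}$ times every value of $1/\rho_\omega$ on $\operatorname{supp}g_J$. The cubes $3J$ overlap $3^m$ times. Summing over $J$, integrating over the planes and summing over $i$ proves (9).

**Step 5: conclusion.** Let $e_b\in\mathbb R^n$ be a unit normal to the subspace defining $X_b$. Let $\omega_b$ have semi-axis $1/\delta$ along $e_b$ and all other semi-axes equal to $1$. Then $|\omega_b|=|\omega|/\delta$, and $\omega_b\subset\theta$ once $K\ge1/\delta$. The set $\{x\in B:z\in X_b\}$ lies in a translate of $2\omega_b^*$.

By (8), Lemma 4.1 and (9),
$$1\lesssim\sum_bA(\omega_b,\theta)^2\,[u^b]_{2\omega}^2\lesssim A^{-2}\max_bA(\omega_b,\theta)^2.$$
The implicit constants depend only on $c_0,C_0,N,k,p$. For $\delta$ small enough, we obtain $A\le\delta^{-\varepsilon}A(\omega_b,\theta)$ for some $b$. This is a contradiction. ∎

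### 4.3 Iteration

Take $\omega=B_{1/R}$ and $\theta=B_2$. The single function $u=\Psi(\cdot/R)E_\mu f$ is admissible. Cauchy–Schwarz, as in Lemma 4.1, gives $[u]_\omega\lesssim\|f\|_{L^2(\mu)}$. Thus $\mathcal E_p(\mu,R)\lesssim A(\omega,\theta)$.

Apply Proposition 4.2 repeatedly. The volume ratio starts at $(2R)^N$, at least halves at each step, and never falls below $1$. So we reach a pair with $B_{1/R}\subset\omega'\subset\theta'\subset K^2\omega'$ and
$$A(\omega,\theta)\le(2R)^{N\varepsilon}A(\omega',\theta').$$
By (5), $A(\omega',\theta')\lesssim_K\kappa_p(\mu,R)$. Renaming $\varepsilon$ proves Theorem A. ∎

## 5. Smooth manifolds

Write $\check\mu=E_\mu1$. We need a standard localization fact. If $\chi$ is supported in $B_R$ and $\|\hat\chi\|_1\lesssim1$, then
$$\|(\chi\check\mu)*g\|_p\lesssim\mathcal E_p(\mu,R)^2\,\|g\|_{p'}.\tag{11}$$
To prove it, split $g$ and a dual function into pieces supported in balls of radius $R$. Only neighbouring pieces interact. For each such pair, write $\chi$ as an integral of characters and use that convolution with $\check\mu$ is $E_\mu E_\mu^*$. The resulting bounds sum because $p'\le2$.

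### Proof of Theorem B

The measure $\sigma$ is comparable to a finite sum of measures $\mu=\Phi_*(dy|_{[0,1]^k})$ with $\Phi$ smooth. It suffices to treat each of these.

Fix $\eta>0$. As in [Li], cut the cube into $O(R^{k\eta})$ cubes of side at most $R^{-\eta}$. On each, replace $\Phi$ by a Taylor polynomial of degree $O_\eta(1)$, with error $O(R^{-N-1})$. This changes the extension operator on $B_R$ by $O(1)$ in norm.

If the Taylor polynomial maps a point into an ellipsoid with semi-axes at least $1/R$, then $\Phi$ maps that point into a fixed dilate of the ellipsoid. So each polynomial piece has Knapp constant $O(\kappa_p(\mu,R))$. Since $\kappa_p(\mu,R)\gtrsim1$, Theorem A and the triangle inequality give the local estimate.

Now suppose $\kappa_p(\mu,\infty)<\infty$. For a unit vector $v$, the function $v\cdot(\Phi-\Phi(y_0))$ cannot be flat at $y_0$. Otherwise, for every $l$, a set of measure $\gtrsim r^k$ would map into an ellipsoid of volume $O(r^l)$. Van der Corput's lemma along lines and compactness then give $|\check\mu(x)|\lesssim|x|^{-c}$ for some $c>0$ [St, Ch. VIII].

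Split $\check\mu$ smoothly into pieces on $|x|\sim2^j$. Convolution with the $j$-th piece has $L^1\to L^\infty$ norm $O(2^{-cj})$. By (11), it has $L^{p'}\to L^p$ norm $O_\varepsilon(2^{j\varepsilon})$. Interpolation gives summable $L^{q'}\to L^q$ bounds for every $q>p$. So $E_\mu:L^2(\mu)\to L^q$ is bounded. Unboundedness below $p_*$ is Knapp's example. ∎

### Proof of Theorem C

Put $p=\frac{2(N+1)}{N-1}$ and $H=\det D^2\phi$. We may assume $\phi\in C_c^\infty(\mathbb R^{N-1})$ and $|H|\le1$. Choose a smooth $a\ge0$, supported in $\frac14\le|t|\le4$ and equal to $1$ on $\frac12\le|t|\le2$. Let $\mu_\lambda$ be the image on the graph of $\lambda^{1/(N+1)}a(H/\lambda)\,dy$. After summation over dyadic $\lambda\le1$, it suffices to prove, for every $\eta>0$,
$$\|\check\mu_\lambda*g\|_p\lesssim_\eta\lambda^{-\eta}\|g\|_{p'}.\tag{12}$$

*The local estimate.* On the graph of a polynomial $\tilde\phi$ of bounded degree,
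$$|\det D^2\tilde\phi|^{1/(N+1)}dy=|\mathsf K|^{1/(N+1)}dS,$$
where $\mathsf K$ is the Gaussian curvature. This measure gives mass $O(|L|^{2/p})$ to every ellipsoid $L$ [Ob1]. Indeed, it is invariant under volume-preserving affine maps, so we may take $L$ to be a ball of radius $r$. Bézout's theorem gives $\int|\mathsf K|\,dS\lesssim1$, and the area inside $L$ is $O(r^{N-1})$. Hölder's inequality bounds the mass by $O(r^{N(N-1)/(N+1)})$.

Repeat the Taylor approximation above, now in $C^2$. Apply Theorem A on the sets where $|\det D^2\tilde\phi|\ge\lambda/8$. This yields
$$\mathcal E_p(\mu_\lambda,R)\lesssim_\eta R^\eta\qquad(R\ge C_\eta/\lambda).\tag{13}$$

*Large times.* For any $v$, the equation $\nabla\phi(y)=v$ has $O_\eta(\lambda^{-\eta})$ solutions with $|H(y)|\ge\lambda/4$. To see this, note that these solutions are $c\lambda$-separated. On each cube of side $\lambda^{\eta/N}$, approximate $\phi$ in $C^2$, on the doubled cube, to within $O(\lambda^3)$ by a polynomial $\tilde\phi$ of degree $O_\eta(1)$. For small $\lambda$, each solution lies within $O(\lambda^2)$ of a nondegenerate solution of $\nabla\tilde\phi=v$. Bézout's theorem bounds the number of the latter.

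Write $x=(x',t)$. Apply stationary phase [Hö, §7.7] on balls of radius $c\lambda$. The derivatives of the amplitude and the inverse of the Hessian are bounded by powers of $1/\lambda$, and hence so are the remainder constants. We obtain
$$|\check\mu_\lambda(x',t)|\lesssim_\eta\lambda^{\frac1{N+1}}\,|t|^{-\frac{N-1}2}\big(\lambda^{-\frac12-\eta}+\lambda^{-C}|t|^{-1}\big),\qquad C=C(N).\tag{14}$$

Take $R$ to be a large multiple of $\lambda^{-C-2}$. Using smooth cutoffs, first in $t$ and then in $x'$, split $\check\mu_\lambda$ into three parts.

1. The part where $|t|\lesssim R$ and $|x'|\lesssim R$ satisfies (12), by (11) and (13).
2. Where $|t|\lesssim R$ and $|x'|\gg R$, integration by parts gives the bound $O_M((\lambda|x'|)^{-M})=O_M(|x|^{-M/2})$. Young's inequality applies.
3. For fixed $|t|\gtrsim R$, convolution in $x'$ has $L^2\to L^2$ norm $O(\lambda^{1/(N+1)})$. Interpolating with (14), and using $1-\frac2p=\frac2{N+1}$, bounds its $L^{p'}\to L^p$ norm by $O(\lambda^{-\eta}|t|^{-2/p})$. The Hardy–Littlewood–Sobolev inequality in $t$ applies.

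This proves (12), and with it Theorem C. ∎
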